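\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfu{{\mathbf u}}\def\bfv{{\mathbf v}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfgam{{\boldsymbol\gamma}}\def\bfxi{{\boldsymbol\xi}}
\def\calC{{\mathcal C}}\def\calE{{\mathcal E}}\def\calL{{\mathcal L}}
\def\calN{{\mathcal N}}\def\calS{{\mathcal S}}\def\calT{{\mathcal T}}
\def\calZ{{\mathcal Z}}
\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\grM{{\mathfrak M}}\def\grm{{\mathfrak m}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\dd{{\,{\rm d}}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Vinogradov's system without the linear equation]{Vinogradov's mean value theorem\\ without the linear equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

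\begin{abstract}
We prove the main conjecture, in every degree and for every number of variables, for the system that remains when the linear equation is removed from Vinogradov's system. The proof rests on essentially optimal bounds for the moments of the number of integer points close to a random polynomial. As an application, we obtain the Hardy--Littlewood asymptotic formula for a class of diagonal systems without linear equations as soon as the number of variables exceeds twice the total degree.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Diophantine system that remains when one equation is struck out of Vinogradov's system. Our main purpose is to determine the number of its solutions, up to a factor $X^\eps$, when the missing equation is the linear one. This estimate allows us to treat certain systems of diagonal equations of differing degrees with no more variables than square-root cancellation would demand.

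We begin by fixing notation. Let $s$, $k$ and $r$ be natural numbers with $r<k$, and put
$$K=\tfrac12k(k+1).$$
We write $I_{s,k,r}(X)$ for the number of integral solutions of the system
\begin{equation}\label{1.1}
x_1^j+\ldots+x_s^j=y_1^j+\ldots+y_s^j\quad (1\le j\le k,\ j\ne r),
\end{equation}
with $1\le x_i,y_i\le X$, and $J_{s,k}(X)$ for the corresponding number when the equation of degree $r$ is restored. The diagonal solutions and Cauchy's inequality show that
$$I_{s,k,r}(X)\gg X^s+X^{2s-K+r}.$$
The {\it main conjecture} for (\ref{1.1}) asserts that this lower bound is sharp apart from a factor $X^\eps$.

\begin{theorem}\label{theorem1.1}
For all $k\ge2$ and $s\ge1$, one has
$$I_{s,k,1}(X)\ll X^{s+\eps}+X^{2s-K+1+\eps}.$$
\end{theorem}

For the complete system, the analogous estimate
\begin{equation}\label{1.2}
J_{s,k}(X)\ll X^{s+\eps}+X^{2s-K+\eps}
\end{equation}
is classical when $k\le2$. It is due to Wooley \cite{Woo2016} when $k=3$, and to Bourgain, Demeter and Guth \cite{BDG2016} when $k\ge4$ (see also \cite{Woo2019}). By summing over the possible discrepancies in the missing equation, one finds that $I_{s,k,r}(X)\ll X^rJ_{s,k}(X)$. This settles the conjecture when $s\ge K$. For $r=1$, however, the critical case is $s=K-1$, and here a whole factor $X$ is lost. The proofs of (\ref{1.2}) do not apply directly, because (\ref{1.1}) is not invariant under translation.

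Brandes and Wooley \cite{BW2017} established the conclusion of Theorem \ref{theorem1.1} for $k\ge3$ and $s\le(k^2-1)/2$. This leaves about $k/2$ values of $s$, among them the critical one, from which all others follow. So far as we are aware, the critical case has not previously been resolved for any $k\ge3$. When $k=3$, Theorem \ref{theorem1.1} states that
$$\int_0^1\!\!\int_0^1\Bigl|\sum_{1\le x\le X}e(\alpha x^3+\beta x^2)\Bigr|^{10}\dd\alpha\dd\beta\ll X^{5+\eps}.$$
Wooley \cite{Woo2015} obtained this bound with $31/6$ in place of $5$. We show in \S4 that Theorem \ref{theorem1.1} persists, uniformly in the coefficients, when the monomials $x^2,\ldots,x^k$ are replaced by arbitrary integral polynomials of these degrees.

The method also yields information when another equation is removed.

\begin{theorem}\label{theorem1.2}
Suppose that $1\le r<k$ and $\tfrac12r(r-1)\le s<K$, and put
$$\Delta=(r-1)\,\frac{2s-r(r-1)}{k(k+1)-r(r-1)}.$$
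Then $I_{s,k,r}(X)\ll X^{s+\Delta+\eps}+X^{2s-K+r+\eps}$.
\end{theorem}

Estimates of this shape are obtained in \cite{BW2017} in a shorter range of $s$. Since $\Delta\le r-1$, Theorem \ref{theorem1.2} confirms the main conjecture for every $r$ when $s\ge K-1$. For $r\ge2$, it does not reach the critical value $s=K-r$.

Both theorems are derived from a result in the metric theory of polynomials modulo one. We identify a point $\beta=(\beta_0,\ldots,\beta_d)$ of $\dbR^{d+1}$ with the polynomial
$$\beta(z)=\beta_0+\beta_1z+\ldots+\beta_dz^d.$$
Let $N(\beta;X,\delta)$ be the number of integers $z$ with $1\le z\le X$ and $\|\beta(z)\|\le\delta$.

\begin{theorem}\label{theorem1.3}
Let $d$ be a natural number, and let $t\ge1$ be real. Then, uniformly for $X\ge1$ and $0<\delta\le1$, one has
$$\int_{[0,1)^{d+1}}N(\beta;X,\delta)^t\dd\beta\ll X^\eps\bigl(X\delta+(X\delta)^t+X^{t-d(d+1)/2}\delta^{d+1}\bigr).$$
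\end{theorem}

None of the three terms can be omitted. The first two are forced by the mean of $N$, and the third comes from the box $|\beta_j|\le\delta X^{-j}/(d+1)$. When $\delta=1/X$, the theorem shows that the moments of $N$ are $O(X^\eps)$ up to the order $\tfrac12(d+1)(d+2)$, and they grow as a power of $X$ thereafter. For integral $t$, these moments are smoothed and normalised versions of the number of solutions of the system
$$h_1z_1^j+\ldots+h_tz_t^j=0\quad(0\le j\le d),$$
with $|h_i|\le1/\delta$ and $1\le z_i\le X$. This is the auxiliary system of \cite{BW2017}, where it is controlled for $t$ up to about $d$. Theorem \ref{theorem1.1} requires the full quadratic range.

Our application concerns diagonal equations. Let $u_2\ge u_3\ge\ldots\ge u_k\ge1$ be integers, and put $D=2u_2+3u_3+\ldots+ku_k$. For $2\le j\le k$, let $C_j=(c_{in}^{(j)})$ be an integral $u_j\times s$ matrix in which any $u_j$ columns are linearly independent. Write $\calN(X)$ for the number of integral solutions of
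\begin{equation}\label{1.3}
\sum_{n=1}^sc_{in}^{(j)}x_n^j=0\quad(1\le i\le u_j,\ 2\le j\le k),
\end{equation}
with $1\le x_n\le X$.

\begin{theorem}\label{theorem1.4}
Suppose that $s>2D$. Then there are numbers $\calC\ge0$ and $\tau>0$ for which
$$\calN(X)=\calC X^{s-D}+O(X^{s-D-\tau}).$$
If {\rm(\ref{1.3})} has a non-singular solution in positive real numbers, and one in every $p$-adic field, then $\calC>0$.
\end{theorem}

The condition $s>2D$ is the limit imposed on the circle method by square-root cancellation. With one equation of each degree $2,\ldots,k$ we need $k^2+k-1$ variables, where a direct appeal to (\ref{1.2}) requires $k^2+k+1$. For $u_2$ quadratic and $u_3$ cubic equations, with $u_2\ge u_3$, we need $4u_2+6u_3+1$ variables. This was known for $u_2=u_3=1$ by work of Wooley \cite{Woo2015}, and for $u_2\ge3u_3$ by work of Brandes and Wooley \cite{BW2021}. In general, Brandes and Parsell \cite{BP2017} required $4u_2+\lfloor20u_3/3\rfloor+1$ variables.

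In \S2 we prove a weighted inequality by iterating the decoupling theorem of \cite{BDG2016} through many scales of fixed ratio. It is a periodic version of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW2020}, found also by Du and Zhang. Versions for cones and with weights appear in \cite{Har2022} and \cite{CLPY2025}, and our passage from a curve to a cone follows Pramanik and Seeger \cite{PS2007}. Decoupling for such cones has been applied to incidences of slabs by Gan, Guo and Wang \cite{GGW2024}. In \S3 we deduce a tail estimate for $N$ with exponent $\tfrac12d(d+1)+1$. This falls short by $d$, but the deficit is recovered exactly by applying the estimate with $\delta$ enlarged as far as possible, and then interpolating through $d+1$ points. Here we borrow from the treatment of well-spaced tubes by Guth, Solomon and Wang \cite{GSW2019}, and from the broad--narrow decomposition of Bourgain and Guth \cite{BG2011}. Theorems \ref{theorem1.1} and \ref{theorem1.2} follow in \S4 by the shifting argument of \cite{Woo2012,Woo2015,BW2017}, and Theorem \ref{theorem1.4} is proved in \S5.

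As usual, $e(\theta)$ denotes $e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. The symbol $\oint$ indicates integration over the unit cube of the appropriate dimension, and $\mes$ is Lebesgue measure on this cube. Statements involving $\eps$ hold for all $\eps>0$, and the value of $\eps$ may change from one estimate to the next. Unless otherwise indicated, implicit constants depend at most on $d$, $k$, $s$, $t$ and $\eps$, and in \S5 also on the matrices $C_j$.

\section{A weighted decoupling inequality}
In this section and the next, we fix a natural number $d$ and write
$$\kappa=\tfrac12d(d+1),\qquad p=2\kappa\qquad\text{and}\qquad\Gamma(y)=(y,y^2,\ldots,y^d).$$
Our starting point is the decoupling theorem for the moment curve.

\begin{lemma}\label{lemma2.1}
Let $Q$ be a power of $2$. For $1\le i\le Q$, let $F_i$ be a Schwartz function on $\dbR^d$ whose Fourier transform is supported within distance $Q^{-d}$ of the arc $\Gamma([(i-1)/Q,i/Q])$. Then
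$$\Bigl\|\sum_{i=1}^QF_i\Bigr\|_p\ll Q^\eps\Bigl(\sum_{i=1}^Q\|F_i\|_p^2\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
This is \cite[Theorem 1.2]{BDG2016} in its standard formulation with Fourier supports (see also \cite{GLYZ2021}). When $d=1$, it follows from Plancherel's theorem.
\end{proof}

We apply this estimate to sums that are large only when $\beta(z)$ is close to an integer for many $z$. When $L>0$, put $w_L(\theta)=(1+L\|\theta\|)^{-2}$. The triangle inequality shows that
\begin{equation}\label{2.1}
(1+L|\eta|)^{-2}w_L(\theta)\le w_L(\theta+\eta)\le(1+L|\eta|)^2w_L(\theta).
\end{equation}
Let $\varphi$ be a smooth function supported in $\tfrac12\le|x|\le2$. For a finite set $\calZ$ of integers, define
$$W_\calZ(\beta;L)=\sum_{z\in\calZ}w_L(\beta(z))$$
and
$$G_\calZ(\beta;L,\varphi)=L^{-1}\sum_{z\in\calZ}\sum_{l\in\dbZ}\varphi(l/L)e(l\beta(z)).$$
Both functions have period $1$ in each coordinate of $\beta$. We frequently use the fact that the integral over the unit cube of such a function is unchanged when a fixed real polynomial of degree at most $d$ is added to $\beta$.

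\begin{lemma}\label{lemma2.2}
Let $L\ge1$, and let $\calZ$ be a non-empty subset of a set of $H$ consecutive integers. Then
$$\oint|G_\calZ(\beta;L,\varphi)|^p\,W_\calZ(\beta;L)^{1-\kappa}\dd\beta\ll H^{1+\eps}L^{-1}.$$
The implicit constant depends only on $d$, $\eps$ and an upper bound for $|\varphi|$, $|\varphi'|$ and $|\varphi''|$.
\end{lemma}

\begin{proof}
We keep $\eps$ fixed in this proof. Let $Q$ be a power of $2$, to be chosen in terms of $d$ and $\eps$. We begin with two reductions. Each costs a factor depending on $Q$, but is made only once.

First, a smooth partition of unity splits $\varphi$ into $O(Q^d)$ pieces, with the first two derivatives of each being $O_Q(1)$. We may therefore suppose that $\varphi$ is supported within distance $Q^{-d}/(4d)$ of a point $x_0$ with $\tfrac12\le|x_0|\le2$. Put $\lambda=x_0L$. Then
\begin{equation}\label{2.2}
|l/\lambda-1|\le Q^{-d}/(2d)\quad\text{whenever}\quad\varphi(l/L)\ne0.
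\end{equation}
Secondly, write $G_\calZ(\beta)=G_\calZ(\beta;L,\varphi)$ and $V_\calZ(\beta)=W_\calZ(\beta;LQ^{-d})$. Since
\begin{equation}\label{2.3}
W_\calZ(\beta;L)\le V_\calZ(\beta)\le Q^{2d}W_\calZ(\beta;L),
\end{equation}
it suffices to estimate
$$A(\calZ)=\oint|G_\calZ(\beta)|^pV_\calZ(\beta)^{1-\kappa}\dd\beta.$$

Suppose that $\calZ\subseteq(a,a+Q^m]$, where $a\in\dbZ$ and $m\ge1$. For $1\le i\le Q$, put
$$\calZ_i=\calZ\cap(a+(i-1)Q^{m-1},a+iQ^{m-1}].$$
In what follows, sums over $i$ are restricted to those indices for which $\calZ_i$ is non-empty. We claim that
\begin{equation}\label{2.4}
A(\calZ)\le C_0Q^{\eps/2}\sum_iA(\calZ_i),
\end{equation}
with a constant $C_0$ that depends only on $d$ and $\eps$, and not on $Q$.

For $\bfu\in\dbR^d$, consider the polynomial
$$\eta_\bfu(z)=\lambda^{-1}\,\bfu\cdot\Gamma\bigl((z-a)/Q^m\bigr).$$
When $z\in\calZ$, one has $|\eta_\bfu(z)|\le2d|\bfu|/L$. On writing $\rho(\bfu)=(1+2d|\bfu|Q^{-d})^2$, we thus see from (\ref{2.1}) that
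\begin{equation}\label{2.5}
\rho(\bfu)^{-1}V_{\calZ_i}(\beta)\le V_{\calZ_i}(\beta+\eta_\bfu)\le\rho(\bfu)V_{\calZ_i}(\beta).
\end{equation}
The same inequalities hold for $V_\calZ=\sum_iV_{\calZ_i}$.

Fix a Schwartz function $\chi$ on $\dbR^d$ with $|\chi|\ge1$ on the unit ball, and with Fourier transform supported in the ball of radius $\tfrac12$ about the origin. For a given $\beta$, put
$$F_i(\bfu)=\chi(Q^{-d}\bfu)\,G_{\calZ_i}(\beta+\eta_\bfu).$$
The second factor is a finite linear combination of exponentials in $\bfu$ with frequencies $(l/\lambda)\Gamma(y)$, where $(i-1)/Q<y\le i/Q$ and $\varphi(l/L)\ne0$. By (\ref{2.2}), each frequency is within distance $\tfrac12Q^{-d}$ of $\Gamma(y)$. Hence Lemma \ref{lemma2.1} applies. Combining it with H\"older's inequality, we obtain
\begin{align*}
\Bigl\|\sum_iF_i\Bigr\|_p^p&\ll Q^{\eps/2}\Bigl(\sum_i\|F_i\|_p^2\Bigr)^\kappa\\
&\le Q^{\eps/2}\,V_\calZ(\beta)^{\kappa-1}\sum_i\|F_i\|_p^p\,V_{\calZ_i}(\beta)^{1-\kappa}.
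\end{align*}
We divide by $V_\calZ(\beta)^{\kappa-1}$, and restrict the integral on the left to $|\bfu|\le Q^d$, where $\rho(\bfu)\le(1+2d)^2$. By applying (\ref{2.5}) on both sides, we find that
\begin{align*}
&\int_{|\bfu|\le Q^d}|G_\calZ(\beta+\eta_\bfu)|^pV_\calZ(\beta+\eta_\bfu)^{1-\kappa}\dd\bfu\\
&\quad\ll Q^{\eps/2}\sum_i\int_{\dbR^d}|\chi(Q^{-d}\bfu)|^p\rho(\bfu)^{\kappa-1}|G_{\calZ_i}(\beta+\eta_\bfu)|^pV_{\calZ_i}(\beta+\eta_\bfu)^{1-\kappa}\dd\bfu,
\end{align*}
with an implicit constant independent of $Q$. Now integrate over $\beta\in[0,1)^{d+1}$. The translations by $\eta_\bfu$ disappear, and on each side the remaining integral over $\bfu$ is $Q^{d^2}$ times a positive constant depending only on $d$. This proves (\ref{2.4}).

We now choose $Q$ so that $Q^{\eps/2}\ge C_0$, and take $n$ to be the least integer with $Q^n\ge H$. Then $n$ applications of (\ref{2.4}) give
\begin{equation}\label{2.6}
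A(\calZ)\le Q^{n\eps}\sum_{z\in\calZ}A(\{z\}).
\end{equation}
The Fourier transform of $\varphi$ is $O((1+|y|)^{-2})$. Since $L\ge1$, Poisson summation shows that $G_{\{z\}}(\beta)\ll w_L(\beta(z))$. By (\ref{2.3}), and on integrating first with respect to $\beta_0$, it follows that
$$A(\{z\})\ll\int_0^1w_L(\theta)^{\kappa+1}\dd\theta\ll L^{-1}.$$
The lemma follows on substituting this bound into (\ref{2.6}).
\end{proof}

\section{Points close to a polynomial}
We now prove Theorem \ref{theorem1.3}. For a finite set $\calZ$ of integers, let $N_\calZ(\beta;\delta)$ denote the number of $z\in\calZ$ with $\|\beta(z)\|\le\delta$. We first show that this function rarely exceeds a fixed multiple of its mean.

\begin{lemma}\label{lemma3.1}
There is an absolute constant $C\ge8$ with the following property. Let $\calZ$ be a non-empty subset of a set of $H$ consecutive integers, and suppose that $0<\delta\le1$ and $R\ge CH\delta$. Then
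$$\mes\{\beta:N_\calZ(\beta;\delta)\ge R\}\ll(H/\delta)^\eps H\delta R^{-\kappa-1}.$$
\end{lemma}

\begin{proof}
Fix a non-negative Schwartz function $\omega$ on $\dbR$ with $\omega\ge1$ on $[-1,1]$, whose Fourier transform $\widehat\omega$ is supported in $[-1,1]$, and put $C=4\widehat\omega(0)$. Fix also a smooth function $\zeta$, supported in $\tfrac12\le|x|\le2$, such that $\sum_{n\ge0}\zeta(2^{-n}x)=1$ for $|x|\ge1$. Let $\calL$ be the set of those numbers $1,2,4,\ldots$ that do not exceed $1/\delta$, and let $\nu$ be its cardinality. Thus $\nu\ll\log(2/\delta)$.

Suppose that $N_\calZ(\beta;\delta)\ge R$, and put
$$Y=\max_{L\in\calL}L\,N_\calZ(\beta;1/L).$$
By considering the largest element of $\calL$, one sees that
\begin{equation}\label{3.1}
Y\ge R/(2\delta)\ge2\widehat\omega(0)H.
\end{equation}
Let $L\in\calL$ and $z\in\calZ$. If $L'$ is the largest element of $\calL$ with $L'\le L$ and $\|\beta(z)\|\le1/L'$, then $w_L(\beta(z))\le4(L'/L)^2$. Consequently,
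\begin{equation}\label{3.2}
W_\calZ(\beta;L)\le4\sum_{\substack{L'\in\calL\\L'\le L}}(L'/L)^2N_\calZ(\beta;1/L')\le8Y/L.
\end{equation}

Let $M\in\calL$ attain the maximum that defines $Y$. By Poisson summation,
$$Y\le M\sum_{z\in\calZ}\sum_{n\in\dbZ}\omega\bigl(M(\beta(z)+n)\bigr)=\sum_{z\in\calZ}\sum_{l\in\dbZ}\widehat\omega(l/M)e(l\beta(z)).$$
In view of (\ref{3.1}), the terms with $l=0$ contribute at most $Y/2$. We split the others dyadically. With $\varphi_{L,M}(x)=\zeta(x)\widehat\omega(Lx/M)$, this gives
$$Y/2\le\sum_{\substack{L\in\calL\\L\le M}}L\,|G_\calZ(\beta;L,\varphi_{L,M})|.$$
Hence there is an $L\le M$ for which $|G_\calZ(\beta;L,\varphi_{L,M})|\ge Y/(2\nu L)$. For this $L$, it follows from (\ref{3.2}) and (\ref{3.1}) that
$$|G_\calZ(\beta;L,\varphi_{L,M})|^p\,W_\calZ(\beta;L)^{1-\kappa}\gg\nu^{-p}(Y/L)^{\kappa+1}\gg\nu^{-p}\bigl(R/(\delta L)\bigr)^{\kappa+1}.$$

The functions $\varphi_{L,M}$ with $L\le M$, together with their first two derivatives, are uniformly bounded. By Lemma \ref{lemma2.2}, therefore, the set of $\beta$ for which the last inequality holds with a given pair $L,M$ has measure
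$$\ll\nu^p(\delta L/R)^{\kappa+1}H^{1+\eps}L^{-1}\le\nu^pH^{1+\eps}\delta R^{-\kappa-1}.$$
There are at most $\nu^2$ such pairs, and the lemma follows.
\end{proof}

Lemma \ref{lemma3.1} is most efficient when $R$ is not much larger than $H\delta$. We can always arrange this by enlarging $\delta$. If the points $z$ are well spread, then only a small part of the enlarged set of polynomials meets the original condition.

\begin{lemma}\label{lemma3.2}
Let $a$, $H$ and $Q$ be integers with $H\ge Q\ge2$. Suppose that $\calZ_0,\ldots,\calZ_d$ are non-empty sets of integers in $(a,a+H]$, any two of which are at distance at least $H/Q$. Let $0<\delta\le1$, and put
$$B(\beta)=\min_{0\le i\le d}N_{\calZ_i}(\beta;\delta).$$
Then, for $t\ge1$, one has
$$\oint B(\beta)^t\dd\beta\ll_QH^\eps\bigl(H\delta+(H\delta)^t+H^{t-\kappa}\delta^{d+1}\bigr).$$
\end{lemma}

\begin{proof}
Put $C_1=(d+2)C$ and $R_0=\max\{1,C_1H\delta\}$. Suppose that $R_0\le R\le H$, and let $\calE$ be the periodic set of those $\beta$ for which $B(\beta)\ge R$. We show that
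\begin{equation}\label{3.3}
\mes\calE\ll_QH^\eps(H\delta)^{d+1}R^{-\kappa-d-1}.
\end{equation}

Write $\delta_1=R/(C_1H)$ and $\delta_2=(d+2)\delta_1$. Then
$$\delta\le\delta_1,\qquad R=CH\delta_2\qquad\text{and}\qquad1/(CH)\le\delta_2\le1/8.$$
Let $\calZ$ be the union of the sets $\calZ_i$, and write $N^*(\beta)=N_\calZ(\beta;\delta_2)$. For $\bfv\in[-\delta_1,\delta_1]^{d+1}$, put
$$\eta_\bfv(z)=\sum_{j=0}^dv_j\bigl((z-a)/H\bigr)^j.$$
Let $\pi(\beta)$ be the proportion of the cube $[-\delta_1,\delta_1]^{d+1}$ on which $\beta+\eta_\bfv\in\calE$. Translation invariance gives
\begin{equation}\label{3.4}
\mes\calE=\oint\pi(\beta)\dd\beta.
\end{equation}

If $\beta+\eta_\bfv\in\calE$, then there are at least $R^{d+1}$ tuples $(z_0,\ldots,z_d)$, with $z_i\in\calZ_i$, for which
\begin{equation}\label{3.5}
\|\beta(z_i)+\eta_\bfv(z_i)\|\le\delta\quad(0\le i\le d).
\end{equation}
Since $|\eta_\bfv(z_i)|\le(d+1)\delta_1$, each of these $z_i$ is counted by $N^*(\beta)$. Thus $\pi(\beta)=0$ unless $N^*(\beta)\ge R$. Moreover, for a given $\beta$, at most $N^*(\beta)^{d+1}$ tuples can arise as $\bfv$ varies.

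Consider one such tuple. The linear map $\bfv\mapsto(\eta_\bfv(z_0),\ldots,\eta_\bfv(z_d))$ has a Vandermonde determinant of modulus at least $Q^{-\kappa}$. Each $\eta_\bfv(z_i)$ lies in $[-\tfrac12,\tfrac12]$, and (\ref{3.5}) confines it to a subset of this interval of measure at most $2\delta$. Hence (\ref{3.5}) holds on a proportion at most $Q^\kappa(\delta/\delta_1)^{d+1}$ of the cube. On summing over the tuples, we infer that
\begin{equation}\label{3.6}
\pi(\beta)\le Q^\kappa\bigl(\delta/(\delta_1R)\bigr)^{d+1}N^*(\beta)^{d+1}.
\end{equation}

We apply Lemma \ref{lemma3.1} with $\delta_2$ in place of $\delta$, at each of the levels $2^jR\le H$ with $j\ge0$. Since $H\delta_2\le R$ and $\kappa\ge d$, we obtain
$$\int_{\substack{\beta\in[0,1)^{d+1}\\N^*(\beta)\ge R}}N^*(\beta)^{d+1}\dd\beta\ll H^\eps R\sum_j(2^jR)^{d-\kappa}\ll H^{2\eps}R^{d+1-\kappa}.$$
Also, one has $\delta/(\delta_1R)=C_1H\delta R^{-2}$. The estimate (\ref{3.3}) therefore follows from (\ref{3.4}) and (\ref{3.6}).

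The function $B$ takes integral values not exceeding $H$. The set on which $B(\beta)<R_0$ contributes nothing to the moment if $R_0=1$, and otherwise contributes $O((H\delta)^t)$. By (\ref{3.3}) and a dyadic dissection, the remaining $\beta$ contribute
$$\ll_QH^\eps(H\delta)^{d+1}\bigl(R_0^{t-\kappa-d-1}+H^{t-\kappa-d-1}\bigr).$$
The second term here is $H^{t-\kappa+\eps}\delta^{d+1}$. The first is at most $H^{1+\eps}\delta$ when $R_0=1$, and is $O(H^\eps(H\delta)^t)$ when $R_0>1$. This completes the proof.
\end{proof}

It remains to deal with points that cluster in short intervals.

\begin{proof}[Proof of Theorem \ref{theorem1.3}]
For a natural number $H$, write
$$M(H)=\oint N(\beta;H,\delta)^t\dd\beta\quad\text{and}\quad\Xi(H)=H\delta+(H\delta)^t+H^{t-\kappa}\delta^{d+1}.$$
An integral translation of $z$ acts on $\beta$ by a unimodular integral matrix. Thus $M(H)$ is also the $t$-th moment of $N_\calZ(\beta;\delta)$ for any set $\calZ$ of $H$ consecutive integers.

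Fix an integer $Q>2d$ with $Q^\eps\ge(4d)^t$. Let $H=Q^m$ with $m\ge1$, and divide the integers of $[1,H]$ into $Q$ consecutive blocks $\calZ$ of length $H/Q$. For a given $\beta$, call a block {\it heavy} if $N_\calZ(\beta;\delta)\ge N(\beta;H,\delta)/(2Q)$. The heavy blocks account for at least half of $N(\beta;H,\delta)$. If there are at most $2d$ of them, then
$$N(\beta;H,\delta)^t\le(4d)^t\sum_\calZ N_\calZ(\beta;\delta)^t.$$
Otherwise there are $d+1$ heavy blocks, no two of which are adjacent. In the notation of Lemma \ref{lemma3.2}, one then has $N(\beta;H,\delta)\le2QB(\beta)$ for one of $O_Q(1)$ choices of $\calZ_0,\ldots,\calZ_d$. It follows that
\begin{equation}\label{3.7}
M(H)\le Q^{1+\eps}M(H/Q)+O\bigl(H^\eps\Xi(H)\bigr).
\end{equation}

Let $P=Q^n$ be the least power of $Q$ with $P\ge X$. When $H\le P$, one has $(P/H)\Xi(H)\le2\Xi(P)$. This is clear if $t\ge\kappa+1$, and for smaller $t$ it follows from the inequality $H^{t-\kappa}\delta^{d+1}\le H\delta$. Since $M(1)\le2\delta$, iteration of (\ref{3.7}) yields
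$$M(P)\ll P^{1+\eps}\delta+P^\eps\sum_{m=1}^nPQ^{-m}\Xi(Q^m)\ll P^{2\eps}\Xi(P).$$
The theorem follows, because $X\le P<QX$.
\end{proof}

\section{Mean value estimates}
In this section we deduce Theorems \ref{theorem1.1} and \ref{theorem1.2}. We may suppose that $X$ is a natural number. Put
$$f(\bfalp)=\sum_{1\le x\le2X}e(\alpha_1x+\ldots+\alpha_kx^k),$$
write $d=k-r$ and $\delta=1/(2sX^r)$, and associate with $\bfalp$ the polynomial
$$\beta_\bfalp(z)=\sum_{j=r}^k\binom jr\alpha_jz^{j-r}.$$
The following lemma is a form of the shifting argument used in \cite{BW2017}.

\begin{lemma}\label{lemma4.1}
One has
$$I_{s,k,r}(X)\ll X^{r-1}\oint|f(\bfalp)|^{2s}N(\beta_\bfalp;X,\delta)\dd\bfalp.$$
\end{lemma}

\begin{proof}
Given a solution of (\ref{1.1}), put $h=\sum_{i=1}^s(x_i^r-y_i^r)$, so that $|h|\le sX^r$. For every integer $z$, the binomial theorem shows that
$$\sum_{i=1}^s\bigl((x_i+z)^j-(y_i+z)^j\bigr)=\begin{cases}0,&\text{when $1\le j<r$,}\\ \binom jrhz^{j-r},&\text{when $r\le j\le k$.}\end{cases}$$
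By orthogonality, the integral
$$U(z,h)=\oint|f(\bfalp)|^{2s}e(-h\beta_\bfalp(z))\dd\bfalp$$
counts the solutions of this system in which the shifted variables lie in $[1,2X]$. In particular, it is non-negative for all integers $z$ and $h$, and
$$X\,I_{s,k,r}(X)\le\sum_{z=1}^X\sum_{|h|\le sX^r}U(z,h).$$

The function $\max\{0,1-\|\theta\|/\delta\}$ has the absolutely convergent Fourier expansion $\sum_hc_he(-h\theta)$, where $c_0=\delta$ and $c_h=\sin^2(\pi h\delta)/(\pi^2h^2\delta)$ for $h\ne0$. These coefficients are non-negative, and $c_h\ge4\delta/\pi^2$ when $|h|\le sX^r$. Hence
$$\delta X\,I_{s,k,r}(X)\ll\sum_{z=1}^X\sum_{h\in\dbZ}c_hU(z,h)\le\oint|f(\bfalp)|^{2s}N(\beta_\bfalp;X,\delta)\dd\bfalp,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.2}]
Put $b=\tfrac12r(r-1)$ and $t=(K-b)/(K-s)$. Then $t\ge1$ and $s=K(1-1/t)+b/t$. By Lemma \ref{lemma4.1} and H\"older's inequality,
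\begin{equation}\label{4.1}
I_{s,k,r}(X)\ll X^{r-1}J_{K,k}(2X)^{1-1/t}\,T^{1/t},
\end{equation}
where
$$T=\oint|f(\bfalp)|^{2b}N(\beta_\bfalp;X,\delta)^t\dd\bfalp.$$
The polynomial $\beta_\bfalp$ does not depend on $\alpha_1,\ldots,\alpha_{r-1}$. When $r\ge2$, orthogonality and (\ref{1.2}) show that the integral of $|f(\bfalp)|^{2b}$ over these variables is at most $J_{b,r-1}(2X)\ll X^{b+\eps}$. When $r=1$, one has $b=0$, and this step is not needed.

The coefficients of $\beta_\bfalp$ are non-zero integral multiples of $\alpha_r,\ldots,\alpha_k$, and so they are independent and uniformly distributed modulo $1$. We may therefore apply Theorem \ref{theorem1.3}. Since $X\delta\le X^{1-r}\le1$ and $\tfrac12d(d+1)+r(d+1)=K-b$, it gives
$$T\ll X^{b+\eps}\bigl(X^{1-r}+X^{t-K+b}\bigr).$$
By (\ref{1.2}), we also have $J_{K,k}(2X)\ll X^{K+\eps}$. Thus (\ref{4.1}) becomes
$$I_{s,k,r}(X)\ll X^{s+r-1+\eps}\bigl(X^{(1-r)/t}+X^{1-K+s}\bigr).$$
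The theorem follows on noting that $\Delta=(r-1)(1-1/t)$.
\end{proof}

When $s<K$, Theorem \ref{theorem1.1} is the case $r=1$ of Theorem \ref{theorem1.2}. For larger $s$ it follows from the case $s=K-1$, since the trivial estimate for the underlying exponential sum gives $I_{s+1,k,1}(X)\le X^2I_{s,k,1}(X)$.

We close this section with the extension promised in the introduction. Let $\phi_j\in\dbZ[x]$ have degree $j$, and consider the system
$$\sum_{i=1}^s\bigl(\phi_j(x_i)-\phi_j(y_i)\bigr)=0\quad(2\le j\le k).$$
By induction on $j$, there are rational numbers $\rho_1=1,\rho_2,\ldots,\rho_k$, depending only on the polynomials, such that every solution satisfies
$$\sum_{i=1}^s(x_i^j-y_i^j)=\rho_j\sum_{i=1}^s(x_i-y_i)\quad(1\le j\le k).$$
If $m$ is the least common denominator of the $\rho_j$, then $\sum_i(x_i-y_i)=mh$ for an integer $h$ with $|h|\le sX$. The proof of Lemma \ref{lemma4.1} now applies with $r=1$ and
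$$\beta_\bfalp(z)=\sum_{j=1}^k\alpha_j\sum_{l=1}^j\binom jlm\rho_lz^{j-l}.$$
The map $\bfalp\mapsto\beta_\bfalp$ is given by a triangular integral matrix with diagonal entries $m,2m,\ldots,km$, and hence preserves measure modulo $1$. The rest of the argument is unchanged. The bound of Theorem \ref{theorem1.1} therefore holds for this system, with an implicit constant independent of the polynomials $\phi_j$.

\section{Systems of diagonal equations}
Our last task is the proof of Theorem \ref{theorem1.4}. Put $u=u_2$ and $w=u_2+\ldots+u_k$. We index the coordinates of $\bfalp\in\dbR^w$ as $\alpha_{ij}$ $(1\le i\le u_j,\ 2\le j\le k)$, and define
$$\gamma_{nj}(\bfalp)=\sum_{i=1}^{u_j}c_{in}^{(j)}\alpha_{ij}\quad\text{and}\quad g_n(\bfalp)=\sum_{1\le x\le X}e\Bigl(\sum_{j=2}^k\gamma_{nj}(\bfalp)x^j\Bigr).$$
By orthogonality,
$$\calN(X)=\oint g_1(\bfalp)\cdots g_s(\bfalp)\dd\bfalp.$$
Theorem \ref{theorem1.1} enters through the following estimate.

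\begin{lemma}\label{lemma5.1}
Whenever $\calS\subseteq\{1,\ldots,s\}$ has $2D$ elements, one has
$$\oint\prod_{n\in\calS}|g_n(\bfalp)|\dd\bfalp\ll X^{D+\eps}.$$
\end{lemma}

\begin{proof}
For $1\le i\le u$, let $k_i$ be the largest $j$ with $u_j\ge i$, and put $D_i=2+\ldots+k_i$. Then $D_1+\ldots+D_u=D$. Split $\calS$ into sets of sizes $2D_1,\ldots,2D_u$, and bound the product over each set by the appropriate power of its largest factor. It then suffices to estimate
$$\oint\prod_{i=1}^u|g_{n_i}(\bfalp)|^{2D_i}\dd\bfalp,$$
where $n_1,\ldots,n_u$ are distinct. This integral counts the solutions of a Diophantine system in $u$ groups of variables. The $i$-th group enters through the sums
$$\sigma_{ij}=\sum_{l=1}^{D_i}(x_{il}^j-y_{il}^j)\quad(2\le j\le k).$$
The columns $n_1,\ldots,n_{u_j}$ of $C_j$ are linearly independent. Thus the equations of degree $j$ determine the sums $\sigma_{ij}$ with $i\le u_j$ in terms of those with $i>u_j$.

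We choose the groups in the order $i=u,u-1,\ldots,1$. When the $i$-th group is reached, the values of $\sigma_{i2},\ldots,\sigma_{ik_i}$ are already fixed. By orthogonality and the triangle inequality, the number of choices for this group is at most $I_{D_i,k_i,1}(X)$. Theorem \ref{theorem1.1} shows this to be $O(X^{D_i+\eps})$, and the lemma follows.
\end{proof}

When $Z\ge1$, let $\calT(Z)$ be the set of triples $(q,\bfa,\bfxi)$ with $q\in\dbZ$, $\bfa\in\dbZ^w$ and $\bfxi\in\dbR^w$ such that
$$1\le a_{ij}\le q\le Z,\quad(q,\bfa)=1\quad\text{and}\quad|\xi_{ij}|\le Z.$$
Integration over $\calT(Z)$ means summation over $q$ and $\bfa$, and integration over $\bfxi$. The major arcs $\grM(Z)$ consist of the points, taken modulo $1$, with coordinates $\alpha_{ij}=a_{ij}/q+\xi_{ij}X^{-j}$. This representation is unique when $2Z^3<X^2$. We put $Z_0=X^{1/(2w+4)}$, and write $\grm$ for the complement of $\grM(Z_0)$. Finally, let $\Lambda$ be the modulus of the product of the determinants formed from the first $u_j$ columns of $C_j$ $(2\le j\le k)$.

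\begin{lemma}\label{lemma5.2}
There is a number $\tau>0$ for which
$$\int_\grm|g_1(\bfalp)\cdots g_s(\bfalp)|\dd\bfalp\ll X^{s-D-\tau}.$$
\end{lemma}

\begin{proof}
We use a standard form of Weyl's inequality (see \cite[Theorem 5.1]{Bak1986}). For each $\eta>0$ there is a number $\sigma>0$ such that, when $X$ is large and $|g_n(\bfalp)|\ge X^{1-\sigma}$, some natural number $q_n\le X^\eta$ satisfies $\|q_n\gamma_{nj}(\bfalp)\|\le X^{\eta-j}$ for $2\le j\le k$. We define $\eta$ by $X^{2u\eta}=Z_0$.

Suppose that $|g_n(\bfalp)|\ge X^{1-\sigma}$ for all $n\le u$. With $q=\Lambda q_1\cdots q_u$, one has $q\ll X^{u\eta}$, and Cramer's rule gives $\|q\alpha_{ij}\|\ll X^{u\eta-j}$ for all $i$ and $j$. Thus $\bfalp\in\grM(Z_0)$. For each $\bfalp\in\grm$, therefore, some factor $g_n$ has modulus less than $X^{1-\sigma}$. We apply Lemma \ref{lemma5.1} to $2D$ of the other factors, and bound the rest trivially. This gives the lemma with $\tau=\sigma/2$.
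\end{proof}

On the major arcs, $g_n$ is modelled by $X$ times the function
$$U_n(q,\bfa,\bfxi)=q^{-1}\sum_{x=1}^qe\Bigl(\sum_{j=2}^k\gamma_{nj}(\bfa)x^j/q\Bigr)\int_0^1e\Bigl(\sum_{j=2}^k\gamma_{nj}(\bfxi)y^j\Bigr)\dd y.$$
Indeed, one has $g_n=XU_n+O(Z^2)$ on $\grM(Z)$ (see \cite[Theorem 7.2]{Vau1997}). Since $|U_n|\le1$ and $\calT(Z)$ has total mass $O(Z^{2w+1})$, it follows that when $Z\ge2$, $X\ge Z^{2w+3}$ and $\calS\subseteq\{1,\ldots,s\}$, then
\begin{equation}\label{5.1}
\int_{\grM(Z)}\prod_{n\in\calS}g_n\dd\bfalp=X^{|\calS|-D}\Bigl(\int_{\calT(Z)}\prod_{n\in\calS}U_n+O(Z^{2w+3}X^{-1})\Bigr).
\end{equation}
The same relation holds with $|g_n|$ and $|U_n|$ in place of $g_n$ and $U_n$.

\begin{lemma}\label{lemma5.3}
When $Z\ge2$, one has
$$\int_{\calT(2Z)\setminus\calT(Z)}|U_1\cdots U_s|\ll Z^{-1/(2uk)}.$$
\end{lemma}

\begin{proof}
The functions $U_n$ do not depend on $X$. We may thus apply (\ref{5.1}), in its version with absolute values, with $2Z$ in place of $Z$ and with $X=(2Z)^{2w+3}$. By Lemma \ref{lemma5.1}, this shows that whenever $\calS$ has $2D$ elements, then
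\begin{equation}\label{5.2}
\int_{\calT(2Z)}\prod_{n\in\calS}|U_n|\ll Z^\eps.
\end{equation}

Consider a point of $\calT(2Z)\setminus\calT(Z)$. Suppose first that $q>Z$, and let $q_n$ be the least common denominator of the numbers $\gamma_{nj}(\bfa)/q$ $(2\le j\le k)$. By Cramer's rule, $q$ divides $\Lambda q_1\cdots q_u$, so that $q_n\gg Z^{1/u}$ for some $n\le u$. For this $n$, Hua's estimate for complete sums \cite[Theorem 7.1]{Vau1997} gives $U_n\ll q_n^{\eps-1/k}$. If instead $|\xi_{ij}|>Z$ for some $i$ and $j$, then $|\gamma_{nj}(\bfxi)|\gg Z$ for some $n\le u$, and \cite[Theorem 7.3]{Vau1997} gives $U_n\ll Z^{-1/k}$. In both cases, some factor is $O(Z^{\eps-1/(uk)})$. Since $s>2D$, we may apply (\ref{5.2}) to a set $\calS$ that omits this factor, and the lemma follows.
\end{proof}

By Lemma \ref{lemma5.3}, the integral of $U_1\cdots U_s$ over $\calT(Z)$ converges absolutely as $Z\to\infty$, and it differs from its limit $\calC$ by $O(Z^{-1/(2uk)})$. We combine this with Lemma \ref{lemma5.2} and the case $Z=Z_0$ of (\ref{5.1}). It follows that, for some $\tau>0$,
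$$\calN(X)=\calC X^{s-D}+O(X^{s-D-\tau}).$$
In particular, one has $\calC\ge0$.

The sum over $(q,\bfa)$ and the integral over $\bfxi$ separate. Hence $\calC$ is the product of the singular series and the singular integral, and both converge absolutely. The singular series is then an absolutely convergent product of $p$-adic densities. By homogeneity and Hensel's lemma, each of these is positive when (\ref{1.3}) has a non-singular solution over $\dbQ_p$. Next consider the image of Lebesgue measure on $[0,1]^s$ under the forms in (\ref{1.3}). By Fourier inversion, it has a continuous density whose value at the origin is the singular integral. A non-singular positive real solution may be scaled to lie in $(0,1)^s$, and the implicit function theorem then shows that this value is positive. Thus $\calC>0$ under the stated hypotheses, and Theorem \ref{theorem1.4} is proved.

\begin{thebibliography}{99}

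\bibitem{Bak1986} R. C. Baker, \emph{Diophantine inequalities}, London Math. Soc. Monographs, New Series, vol. 1, Oxford University Press, Oxford, 1986.

\bibitem{BDG2016} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BG2011} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{BP2017} J. Brandes and S. T. Parsell, \emph{Simultaneous additive equations: repeated and differing degrees}, Canad. J. Math. \textbf{69} (2017), 258--283.

\bibitem{BW2017} J. Brandes and T. D. Wooley, \emph{Vinogradov systems with a slice off}, Mathematika \textbf{63} (2017), 797--817.

\bibitem{BW2021} J. Brandes and T. D. Wooley, \emph{Optimal mean value estimates beyond Vinogradov's mean value theorem}, Acta Arith. \textbf{200} (2021), 149--182.

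\bibitem{CLPY2025} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, preprint, 2025.

\bibitem{GGW2024} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\dbR^n$}, Camb. J. Math. \textbf{12} (2024), 535--561.

\bibitem{GLYZ2021} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{GIOW2020} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{GSW2019} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{Har2022} T. L. J. Harris, \emph{Improved bounds for restricted projection families via weighted Fourier restriction}, Anal. PDE \textbf{15} (2022), 1655--1701.

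\bibitem{PS2007} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{Woo2012} T. D. Wooley, \emph{The asymptotic formula in Waring's problem}, Int. Math. Res. Not. IMRN (2012), no. 7, 1485--1504.

\bibitem{Woo2015} T. D. Wooley, \emph{Rational solutions of pairs of diagonal equations, one cubic and one quadratic}, Proc. London Math. Soc. (3) \textbf{110} (2015), 325--356.

\bibitem{Woo2016} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.

\bibitem{Woo2019} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

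\end{thebibliography}
\end{document}
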